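\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{problemintro}{Problem}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fom}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\title{Tight closure is undecidable in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\tableofcontents

\section*{Introduction}

This paper connects the Frobenius pull-back of vector bundles on a punctured
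surface singularity with the theory of computation. We show that the
successive pull-backs of a bundle of rank two can carry out an arbitrary
program, and that the outcome of the program is recorded by the tight closure
of an ideal with three generators.

Let $R$ be a Noetherian domain of characteristic $p>0$ and let
$I=(f_1,\dots,f_n)$. For a power $Q$ of $p$ put $I^{[Q]}=(f_1^Q,\dots,f_n^Q)$.
An element $f$ lies in the \emph{tight closure} $I^*$ of Hochster and Huneke
\cite{HH1} if there is $c\neq 0$ with $cf^Q\in I^{[Q]}$ for all large $Q$. It
lies in the \emph{Frobenius closure} $I^F$ if $f^Q\in I^{[Q]}$ for some $Q$, and
in the \emph{plus closure} $I^+$ if $f\in IR'$ for some finite extension domain
$R'$ of $R$. One has $I^F\subseteq I^+\subseteq I^*$.

\medskip
{\em Three problems}

\medskip
Brenner's thesis \cite{Br1} is built around several questions. Its Problems 1,
2 and 4 lead to the following ones.

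\begin{problemintro}
Can one decide whether a given element lies in $I^*$?
\end{problemintro}

\begin{problemintro}
Does every containment $f\in I^*$ have a finite witness, for instance a finite
extension $R'$ with $f\in IR'$?
\end{problemintro}

\begin{problemintro}
Can one decide whether a given affine-linear bundle is an affine scheme?
\end{problemintro}

Dimension two is where the most is known. Let $I$ be a homogeneous primary
ideal in a normal standard-graded domain of dimension two. Then Brenner
describes $I^*$ through the slopes of the bundle of relations on the
corresponding projective curve. He treats ideals with three generators in
detail in \cite[4.5 and 5.4]{Br1} and \cite{Br2}. Over a finite field he proves
$I^*=I^+$ in \cite{Br3} and obtains test exponents, hence an algorithm, in
\cite{Br4}.

In the other direction, Brenner and Monsky \cite{BM} found such a ring, over a
transcendental extension of $\overline{\FF}_2$, in which $I^*\neq I^+$; a second
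example is given in \cite{Bo}. This excludes one particular kind of witness. It
does not exclude other kinds, nor an algorithm.

\medskip
{\em The result}

\medskip
We prove that all three problems have a negative answer for normal surfaces, in
every positive characteristic.

\begin{maintheorem}
Let $p$ be a prime and let $W_0,W_1\subseteq\NN$ be disjoint recursively
enumerable sets. There exist a finite field $k$ of characteristic $p$, a
two-dimensional geometrically normal domain $R$ of finite type over the
rational function field $k(u)$, a maximal ideal $\fom$ outside which $\Spec R$
is smooth, elements $f_0,f_1,f_2\in R$ and a computable sequence $h_n\in R$,
such that the ideals
$$I_n=(f_1,f_2,h_n)$$
are $\fom$-primary and the following hold.
\begin{enumerate}
\item $f_0\in I_n^*$ if and only if $n\notin W_0$.
\item If $n\in W_1$, then $f_0\in I_n^F$.
\end{enumerate}
Both statements remain true after extending the field $k(u)$, and after
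localizing or completing at $\fom$.
\end{maintheorem}

The ring, the element and two of the three generators are fixed. It follows that
membership is undecidable for \emph{every} operation lying between Frobenius
closure and tight closure (Corollary \ref{between}). No effectively checkable
notion of witness accounts for all of tight closure (Corollary \ref{witness}).
Affineness of affine-linear bundles of rank two over a fixed smooth surface is
undecidable as well (Corollary \ref{affine}). Neither the dimension nor the
number of generators can be lowered (Remark \ref{sharp}). Our examples are not
graded, and we do not settle Problem 1 for homogeneous ideals in graded rings
of dimension two over $k(u)$.

\medskip
{\em From programs to bundles}

\medskip
As in \cite{Br1} we regard $f_0$ as a cohomology class of the bundle of
relations. Our bundles depend on a point $x$ of an affine space. We construct
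the surface so that a Frobenius pull-back of the bundle belonging to $x$ is the
bundle belonging to a new point. Its coordinates are the reciprocals of
prescribed linear forms in the Frobenius powers of the old ones.

The coefficients of these linear forms may have poles in a parameter $t$ of the
singularity. The value at $t=0$ of $1/(M+t^{-1}L)$ is $0$ if $L\neq0$ and $1/M$
if $L=0$. In this way the Frobenius can test whether a quantity vanishes and
then continue along either of two paths. This is the point at which we have to
give up the grading.

Chapter 1 shows that such maps simulate counter machines. Chapter 2 constructs
the surface from explicit equations. Chapter 3 follows the cohomology class
through the pull-backs, and Chapter 4 draws the conclusions.

Some ingredients are modelled on earlier work. Bundles of relations which
reproduce themselves under Frobenius occur in Brenner and Kaid \cite{BK}. The
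importance of a transcendental constant was discovered in \cite{BM}. Encoding
machines in piecewise defined maps is a familiar device, see for example
\cite{Mo}. The correction of polynomials in Lemma \ref{patch} imitates the
patching process used for theorems of Fekete--Szeg\H{o} type \cite{Ru}. No
result of these four works is used in the proofs.

\section{Counter machines and rational maps with zero tests}

This chapter is elementary and does not involve tight closure. We describe the
maps which the Frobenius will realize, and we show that they are universal for
computation.

\subsection{The map defined by a matrix of Laurent polynomials}

\begin{definition}\label{map}
Let $K$ be a field of characteristic $p$ and let $\Lambda=(\Lambda_{ji})$ be an
$N\times N$ matrix over $\FF_p[t,t^{-1}]$. For $x\in K^N$ consider the Laurent
polynomials $(\Lambda x)_j=\sum_i\Lambda_{ji}x_i$. If none of them lies in
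$tK[t]$, we define $\varphi(x)\in K^N$ by
$$\varphi(x)_j=\frac1{(\Lambda x)_j}\Big|_{t=0}\,.$$
Otherwise $\varphi(x)$ is undefined. We say that $x$ \emph{runs forever} if
$\varphi^n(x)$ is defined for all $n$, and that $x$ \emph{stops at time} $n$ if
$\varphi^n(x)=0$.
\end{definition}

Thus $\varphi(x)_j=0$ if $(\Lambda x)_j$ has a pole, and otherwise
$\varphi(x)_j$ is the reciprocal of its constant term. The point $\varphi(0)$
is undefined, so a point stops at most once.

\subsection{Simulation of a machine}

A \emph{counter machine} has finitely many counters, holding natural numbers,
and finitely many states. A non-final state $a$ acts on one counter $i(a)$ and
is of one of two kinds. An \emph{adding} state increases the counter by one and
passes to its successor. A \emph{testing} state has two successors. It passes
to the first if the counter is zero; otherwise it decreases the counter by one
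and passes to the second. A final state changes nothing and is its own
successor.

Such machines compute all partial recursive functions \cite[Chapter 11]{Mi}.
Hence, for disjoint recursively enumerable sets $W_0,W_1$, there is a machine
with a non-final initial state and two final states $\omega_0,\omega_1$ with the
following property. Started with the counters $(n,0,\dots,0)$, it reaches
$\omega_0$ if $n\in W_0$, it reaches $\omega_1$ if $n\in W_1$, and otherwise it
reaches neither.

\begin{proposition}\label{machine}
Let $W_0,W_1\subseteq\NN$ be disjoint recursively enumerable sets. There exist
$N\geq2$, an $N\times N$ matrix $\Lambda$ over $\FF_p[t,t^{-1}]$ with zero
diagonal, and a computable sequence $x(n)\in\FF_p(u)^N$, such that the following
hold.
\begin{enumerate}
\item If $n\in W_0$, then $x(n)$ stops at an even time.
\item If $n\in W_1$, then $x(n)$ stops at an odd time.
\item Otherwise $x(n)$ runs forever.
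\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Gates.} For two linear forms $L,M$ over $\FF_p$, the \emph{gate} $[L;M]$
is the partial function with value $0$ where $L\neq0$, and with value $1/M$
where $L=0\neq M$. The gate $[0;M]$ inverts a non-zero quantity. Suppose that
one of the available quantities is the constant $1$. Then $[0;1]$ reproduces
this constant, and $[1-\epsilon;1]$ reproduces a quantity $\epsilon\in\{0,1\}$.

\emph{Codes.} Put
$$c_0=u,\qquad c_{r+1}=u+\frac{c_r}{1+c_r}\,.$$
By induction every $c_r\in\FF_p(u)$ has a simple pole at $u=\infty$. Hence
$c_r\neq0,-1$, and $c_r=u$ only for $r=0$. Take the machine described above. The
\emph{code} of a configuration consists of the quantities $1,u,\epsilon_a,d_i$.
Here $\epsilon_a$ is $1$ for the current state and $0$ for the other states, and
$d_i=c_r$ if counter $i$ holds $r$.

\emph{One step of the machine.} We compute the code of the next configuration in
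four rounds. Every round is a list of gates whose linear forms involve only the
results of the preceding round.

Round 1 produces $1,u^{-1},\epsilon_a,d_i^{-1}$, and for each testing state $a$
the quantity
$$\eta_a=[1-\epsilon_a;\,d_{i(a)}].$$
Round 2 produces $1,u,\epsilon_a,d_i$, and for each testing state $a$ the
quantity
$$\delta_a=[\eta_a-u^{-1};\,1].$$
So $\delta_a=1$ if $a$ is the current state and its counter is zero, and
$\delta_a=0$ otherwise. Let $\epsilon'_b\in\{0,1\}$ indicate that $b$ is the
next state. Let $\kappa_i^+,\kappa_i^-\in\{0,1\}$ indicate that counter $i$ is
to be increased, respectively decreased. Each of these is a sum of terms
$\epsilon_a$, $\delta_a$ and $\epsilon_a-\delta_a$, hence a linear form in the
results of round 2.

Round 3 produces $1,u^{-1},\epsilon'_b,\kappa_i^{\pm}$ and the two summands of
$$e_i=[\kappa_i^-;\,d_i]+[1-\kappa_i^-;\,d_i-u].$$
Round 4 produces $1,u,\epsilon'_b$ and the two summands of
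$$d_i'=[0;\,e_i+\kappa_i^+-\kappa_i^-]+[1-\kappa_i^+;\,u^{-1}].$$
Let $d_i=c_r$. If the counter is unchanged, then $d_i'=c_r$. If it is increased,
then $d_i'=(c_r^{-1}+1)^{-1}+u=c_{r+1}$. If it is decreased, then $r\geq1$ and
$d_i'=((c_r-u)^{-1}-1)^{-1}=c_{r-1}$. In each case all gates are defined. The
new code consists of linear forms in the results of round 4, so these results
can serve as the input of round 1.

Starting from the configuration with input $n$ and repeating the four rounds, we
obtain a sequence $Y_1,Y_2,\dots$ of lists of results. The list $Y_{4m}$ gives
the code after $m$ steps.

\emph{The matrix.} We take one coordinate for each gate. These coordinates form
four blocks, one for each round, and the linear forms of a block involve only
the cyclically preceding block. We add two further coordinates
$\theta_1,\theta_2$, both with the gate $[1-\tau;1]$. Here $1$ is read from
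block 4, and
$$\tau=(\epsilon'_{\omega_0}\text{ in block 4})
+(\epsilon_{\omega_1}\text{ in block 1}).$$
For a coordinate with gate $[L;M]$, the corresponding row of $\Lambda$ is the
linear form
$$M+t^{-1}L+t^{-2}\theta,$$
where $\theta=\theta_2$ in the row of $\theta_1$, and $\theta=\theta_1$ in all
other rows. The diagonal of $\Lambda$ is zero. At a point with
$\theta_1=\theta_2=0$ the map $\varphi$ evaluates all gates simultaneously. A
point with $\theta_1=\theta_2=1$ is sent to $0$.

Put $x(n)=(Y_1,Y_2,Y_3,Y_4,0,0)$. As long as the $\theta_i$ have vanished at all
earlier times, the blocks of $\varphi^j(x(n))$ hold $Y_{j+1},\dots,Y_{j+4}$ in
cyclic order. If no final state is reached, then $\tau$ is always $0$ and $x(n)$
runs forever. If $\omega_0$ is first reached after $m\geq1$ steps, then $\tau$
first becomes $1$ at time $4m-4$. The $\theta_i$ become $1$ at time $4m-3$, and
$x(n)$ stops at time $4m-2$. If $\omega_1$ is reached instead, everything
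happens one unit of time later.
\end{proof}

\section{Construction of the surface}

To any matrix $\Lambda$ with zero diagonal we now attach a finite cover of the
plane. On the cover, along the preimage of $N$ lines through the origin, a
Frobenius power will act through $\Lambda$.

\subsection{Algebraic functions with prescribed jets}

\begin{situation}\label{plane}
Let $N\geq2$. Let $k$ be a finite field of characteristic $p$ containing
distinct elements $\alpha_1,\dots,\alpha_N$ and an element $\zeta\neq0,1$. In
$k[t,t^{-1},y]$ put
$$z=\frac yt,\qquad z_j=z-\alpha_j,\qquad
E_i=\prod_{j\neq i}\frac{z_j}{\alpha_i-\alpha_j},\qquad
g=\prod_{j=1}^N(y-\alpha_jt)=t^N\prod_{j=1}^N z_j\,.$$
Thus $E_i\equiv1\bmod z_i$, and $E_i\equiv0\bmod z_j$ for $j\neq i$. The letter
$q$ denotes a power of the cardinality of $k$, and $w=\lceil 3q/4\rceil$.
\end{situation}

The next lemma provides functions which are prescribed to order $q$, up to a
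choice between two values, and whose poles have order only about $3q/4$.

\begin{lemma}\label{patch}
In Situation {\rm\ref{plane}}, let polynomials
$\lambda_{ij}\in k[t,t^{-1}][X]$ of degree at most one be given for $i\neq j$.
For all sufficiently large $q$ there exist a normal domain $B$, which is a finite
extension of $k[t,y]$, and elements $\psi_1,\dots,\psi_N\in t^{-w}B$, such that
the following congruences hold in $B_t$.
\begin{enumerate}
\item $(\psi_j-E_j)(\psi_j-\zeta E_j)\equiv0\bmod z_j^q$ for all $j$.
\item $\psi_i\equiv\lambda_{ij}(\psi_j)\bmod z_j$ for all $i\neq j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a power $m\geq8$ of $p$. We compute in $k[t,t^{-1}][z][X_1,\dots,X_N]$. Put
$G_i=(X_i-E_i)(X_i-\zeta E_i)$. For $i\neq j$ let $H_{ij}$ be the remainder of
$$(X_i-\lambda_{ij}(X_j))^{2m}-G_i^m$$
on division by $G_j$, with respect to the variable $X_j$. Since $m$ is a power
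of $p$, both terms are monic quadratic polynomials in $X_i^m$. Therefore
$H_{ij}$ has degree at most $m$ in $X_i$, and we may expand
$$H_{ij}=\sum_{0\leq r\leq m/2}H_{ijr}\,G_i^r,$$
where $H_{ijr}$ has degree at most one in each of $X_i$ and $X_j$. So far nothing
depends on $q$.

By the Chinese remainder theorem there is $\pi_{ij}\in k[z]$ of degree less than
$q+2mN$ with
$$\pi_{ij}\equiv0\bmod z_i^q,\qquad \pi_{ij}\equiv1\bmod z_j^{2m},\qquad
\pi_{ij}\equiv0\bmod z_l^{2m}\quad(l\neq i,j).$$
We define
$$F_i=G_i^m+\sum_{j\neq i}\ \sum_{0\leq r\leq m/2}
\pi_{ij}^{\,m-r}H_{ijr}\,G_i^r\,.$$

Substitute $z=y/t$ and $X_l=Z_l/t^w$, and multiply by $t^{2mw}$. We claim that,
for large $q$, the result $\widetilde F_i$ lies in $k[t,y][Z_1,\dots,Z_N]$ and
equals $Z_i^{2m}$ plus terms of total degree less than $2m$ in the $Z_l$.

A monomial $t^{-a}z^bX^\iota$ of $F_i$ turns into
$t^{w(2m-|\iota|)-a-b}y^bZ^\iota$. In the following estimates $C$ is a constant
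independent of $q$. For the monomials of $G_i^m-X_i^{2m}$ we have $|\iota|<2m$
and $a+b\leq C$, so the new exponent of $t$ is at least $w-C$. Now consider a
summand with index $r$, and put $d=m-r\geq4$. Its monomials satisfy
$|\iota|\leq2r+2=2m-(2d-2)$ and $a+b\leq dq+C$. So the new exponent of $t$ is at
least
$$\tfrac34q(2d-2)-dq-C=\tfrac12q(d-3)-C\geq\tfrac12q-C.$$
This proves the claim.

For a degree order the $\widetilde F_i$ have the pairwise coprime leading
monomials $Z_i^{2m}$, with coefficient $1$. Hence
$k[t,y][Z_1,\dots,Z_N]/(\widetilde F_1,\dots,\widetilde F_N)$ is free of rank
$(2m)^N$ over $k[t,y]$. Let $B$ be the normalization of its quotient by a prime
ideal lying over $(0)$, and let $\psi_i$ be the image of $Z_i/t^w$. Then
$F_i(\psi)=0$ for all $i$.

Since $z_j^q$ divides every $\pi_{jl}$, the equation $F_j(\psi)=0$ shows that
$G_j(\psi)/z_j^q$ is integral over the normal domain $B_t$. This gives (i).

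Let $i\neq j$. We may assume $q\geq2m$, so that
$G_j(\psi)\equiv0\bmod z_j^{2m}$. Modulo $z_j^{2m}$ we then get
$$0=F_i(\psi)\equiv G_i(\psi)^m+H_{ij}(\psi)
\equiv(\psi_i-\lambda_{ij}(\psi_j))^{2m}.$$
Using normality once more, we obtain (ii).
\end{proof}

\subsection{Realizing a matrix by the Frobenius}

\begin{proposition}\label{realize}
In Situation {\rm\ref{plane}}, let $\Lambda$ be an $N\times N$ matrix over
$\FF_p[t,t^{-1}]$ with zero diagonal. For all sufficiently large $q$ there exist
a normal domain $B$, which is a finite extension of $k[t,y]$, and elements
$\beta_i,\gamma_i\in B_t$ and $\Phi_i\in tB$, such that the following hold.
\begin{enumerate}
\item Modulo $gB_t$ we have $\beta_i\gamma_j\equiv0$ for $i\neq j$, and
$\sum_j\beta_j\gamma_j\equiv1$.
\item Modulo $g^qB_t$ we have
$\beta_i^q\equiv\Phi_i+g^{q-1}\sum_j\Lambda_{ji}\gamma_j$ for all $i$.
\item For all $i,j$ we have $t^{q-1}\Lambda_{ji}\in\FF_p[t]$, and the elements
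$t^{q-1}\beta_i$ and $t^{q-1}\Lambda_{ji}\gamma_j$ lie in $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $(1+\zeta-\sigma)/\zeta=\sigma^{-1}$ for $\sigma\in\{1,\zeta\}$. We
apply Lemma \ref{patch} with
$\lambda_{ij}(X)=-t^{-2N}\Lambda_{ji}(1+\zeta-X)/\zeta$, and we put
$$\beta_i=t^NE_i\psi_i,\qquad
\gamma_i=t^{-N}E_i\,\frac{1+\zeta-\psi_i}{\zeta},\qquad
\Phi_i=t^{Nq}E_i^{q-1}\psi_i\,.$$
From $t^{N-1}E_i\in k[t,y]$ and $t^w\psi_i\in B$ we get $t^w\beta_i\in B$,
$t^{w+2N}\gamma_i\in B$ and $\Phi_i\in t^{q-w}B$. As $q-w$ tends to infinity, we
have $\Phi_i\in tB$ and (iii) for large $q$.

By normality it suffices to check (i) and (ii) in the localization of $B_t$ at a
prime of height one containing $g$. Such a prime contains exactly one $z_j$, and
in the localization $g$ and $z_j$ differ by a unit. The two factors in Lemma
\ref{patch}(i) differ by the unit $(1-\zeta)E_j$. So there is
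$\sigma\in\{1,\zeta\}$ with
$$\psi_j\equiv\sigma E_j\bmod g^q.$$
Modulo $g$ it follows that $\beta_j\equiv t^N\sigma$ and
$\gamma_j\equiv t^{-N}\sigma^{-1}$, and for $i\neq j$ that
$$\beta_i\equiv\gamma_i\equiv0,\qquad
\psi_i\equiv-t^{-2N}\Lambda_{ji}\sigma^{-1}.$$
This proves (i). It also shows that the sum in (ii) is congruent modulo $g$ to
its single term $\Lambda_{ji}\gamma_j$.

Let $i=j$. Then this term is zero. Since $\sigma^q=\sigma$ and
$E_j^q\equiv1\bmod g^q$, both $\beta_j^q$ and $\Phi_j$ are congruent to
$t^{Nq}\sigma$ modulo $g^q$.

Let $i\neq j$. Then $\beta_i^q\equiv0\bmod g^q$. The unit $t^NE_i/g$ is
congruent modulo $g$ to an element of $k^\times$, so its $(q-1)$-th power is
congruent to $1$. Therefore
$$\Phi_i=t^N(t^NE_i)^{q-1}\psi_i\equiv t^Ng^{q-1}\psi_i
\equiv-g^{q-1}\Lambda_{ji}\gamma_j\mod g^q.$$
This proves (ii).
\end{proof}

\section{Frobenius pull-backs of the relation bundle}

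In this chapter we show that the Frobenius moves a certain family of relation
bundles according to the map $\varphi$ of Definition \ref{map}. We then exhibit
one element whose membership in the tight closure detects the fate of an orbit.

\subsection{The forcing data}

\begin{situation}\label{local}
Let $\Lambda,k,q,B,\beta_i,\gamma_i,\Phi_i$ be as in Proposition \ref{realize}.
In an algebraic closure of the quotient field of $B$ choose $\mu,\nu$ such that
$s=\mu+\nu$ and $\rho=\mu\nu$ satisfy
$$s^{2q^2}=t,\qquad\rho^{q+1}=g\,.$$
As $g$ is monic in $y$, the ring $B[\mu,\nu]$ is a finite extension of the
polynomial ring $k[\mu,\nu]$.

Let $S$ be any two-dimensional normal Noetherian local domain which is a
$B[\mu,\nu]$-algebra and in which $\mu,\nu$ are parameters. Let $K$ be a subfield
of $S$. Then $S$ contains $\O=K[t]_{(t)}$. Moreover $S$ is Cohen--Macaulay and
$S_t\cap S_g=S$. For $x\in\O^N$ we write $\bar x\in K^N$ for the value at $t=0$,
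and we put
$$\beta_x=\sum_ix_i\beta_i,\qquad I_x=(t^q,\,g,\,t^q\beta_x)\subseteq S.$$
Finally we put
$$\xi=\mu/s\in S_t,\qquad f_0=t^q\rho^q\xi\in k[\mu,\nu].$$
\end{situation}

For a vector or a matrix, the exponent $[Q]$ means that each entry is raised to
the power $Q$. For an $S_t$-submodule $L\subseteq S_{tg}^2$, we let $L^{[Q]}$ be
the $S_t$-module generated by the $v^{[Q]}$, $v\in L$. We set
$$L_x=\{(r_1,r_2)\in S_t^2:\ r_1\equiv\beta_xr_2\bmod gS_t\},\qquad
v_0=(\rho^q\xi,0).$$
The module $L_x^{[Q]}$ has the basis $(g^Q,0)$, $(\beta_x^Q,1)$.

The relation bundle of the three generators of $I_x$ on the punctured spectrum is
obtained by gluing $S_g^2$ and $L_x$ inside $S_{tg}^2$. The vector $v_0$ is a
\v{C}ech representative of the class attached to $f_0$ in \cite[2.4]{Br1}. We
need this only in the following form.

\begin{lemma}\label{cech}
In Situation {\rm\ref{local}}, let $c\in S$ and let $Q$ be a power of $p$. Then
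$cf_0^Q\in I_x^{[Q]}$ if and only if $c\,v_0^{[Q]}\in S_g^2+L_x^{[Q]}$.
\end{lemma}

\begin{proof}
Both $c\,v_0^{[Q]}$ and $L_x^{[Q]}$ lie in $S_t^2$, and $S_t\cap S_g=S$. So we
may replace $S_g^2$ by $S^2$ in the second condition. It then says that
$$c(\rho^q\xi)^Q\in S+S\beta_x^Q+S_t\,g^Q.$$
Multiplying by $t^{qQ}$ and using $S\cap g^QS_t=g^QS$, we see that this is
equivalent to the first condition.
\end{proof}

\subsection{One Frobenius step}

\begin{lemma}\label{step}
In Situation {\rm\ref{local}}, let $x\in\O^N$. Then the following hold.
\begin{enumerate}
\item Suppose that $\varphi(\bar x)$ is defined. Then there exist $x'\in\O^N$
with $\overline{x'}=\varphi(\bar x)^{[q]}$ and $\Phi\in tS$ such that
$$T(r_1,r_2)=\Big(r_2,\ \frac{r_1-\Phi r_2}{g^{q-1}}\Big)$$
maps $L_x^{[q]}$ onto $L_{x'}$.
\item Suppose that $\bar x=0$. Then there exists $\Psi\in tS$ such that
$$T(r_1,r_2)=\Big(\frac{r_1-\Psi r_2}{g^{q}},\ r_2\Big)$$
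maps $L_x^{[q]}$ onto $S_t^2$.
\end{enumerate}
In both cases $T\in\operatorname{GL}_2(S_g)$.
\end{lemma}

\begin{proof}
Put
$$\ell_j=\sum_i\Lambda_{ji}x_i^q,\qquad \Phi=\sum_ix_i^q\Phi_i\in tS,\qquad
\gamma=\sum_j\ell_j\gamma_j\,.$$
Proposition \ref{realize}(ii) gives
\begin{equation}\label{frob}
\beta_x^q\equiv\Phi+g^{q-1}\gamma\mod g^qS_t\,.
\end{equation}

(i). We have $x_i^q\equiv\bar x_i^q\bmod t^q\O$. By Proposition
\ref{realize}(iii) it follows that
$\ell_j\equiv(\Lambda\bar x^{[q]})_j\bmod t\O$. Since $\Lambda$ has its
coefficients in $\FF_p$, the Laurent polynomial $(\Lambda\bar x^{[q]})_j$ arises
from $(\Lambda\bar x)_j$ by raising each coefficient to the power $q$. Hence
$x_j'=1/\ell_j$ lies in $\O$ and has the value $\varphi(\bar x)_j^q$ at $t=0$.

The map $T$ sends $(g^q,0)$ to $(0,g)$. By \eqref{frob} it sends
$(\beta_x^q,1)$ to $(1,\gamma)$ plus a multiple of $(0,g)$. So the image of
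$L_x^{[q]}$ is
$$\{(r_1,r_2)\in S_t^2:\ r_2\equiv\gamma r_1\bmod gS_t\}.$$
By Proposition \ref{realize}(i) we have
$\beta_{x'}\gamma\equiv\sum_jx_j'\ell_j\beta_j\gamma_j\equiv1\bmod gS_t$. Hence
the image is $L_{x'}$.

(ii). Now $x_i^q\in t^q\O$, so $\gamma\in tS$ by Proposition \ref{realize}(iii).
Put $\Psi=\Phi+g^{q-1}\gamma\in tS$. By \eqref{frob} the vectors $(g^q,0)$ and
$(\Psi,1)$ form a basis of $L_x^{[q]}$, and $T$ sends them to the standard basis.
\end{proof}

\subsection{Orbits and tight closure}

The following ring keeps the size of our cocycles under control.

\begin{lemma}\label{ringV}
In Situation {\rm\ref{local}}, let
$V=S[\mu/\nu,\,\nu/\mu,\,\nu/s]\subseteq S_{tg}$. Then the following hold.
\begin{enumerate}
\item $V\subseteq S_g+S_t$.
\item $\xi\in V$ and $t\in\rho^{q^2}V$.
\item If $c\in S$ and $c(\xi/\rho)^Q\in S_g+S_t$ for infinitely many powers $Q$
of $p$, then $c=0$.
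\end{enumerate}
\end{lemma}

\begin{proof}
Put $\chi=\mu/\nu$, so that $\nu/s=1/(1+\chi)$.

(i). By partial fractions, $V$ is generated as an $S$-module by the elements
$\chi^i$, $i\in\mathbb Z$, and $(1+\chi)^{-j}$, $j\geq1$. The former lie in $S_g$
and the latter in $S_t$.

(ii). We have $\xi=1-\nu/s$ and $s^2/\rho=\chi+2+\chi^{-1}$, and $t=s^{2q^2}$.

(iii). The elements $s,\rho$ form a regular sequence. Therefore the condition
$c\mu^Q/(s\rho)^Q\in S_\rho+S_s$ implies
$$c\mu^Q\in(s^Q,\rho^Q)=(s^Q,\mu^{2Q}).$$
Since $s,\mu$ is a regular sequence too, we get $c\in(s^Q,\mu^Q)$. Krull's
intersection theorem now gives $c=0$.
\end{proof}

\begin{theorem}\label{orbit}
In Situation {\rm\ref{local}}, let $x\in K^N$. Then the following hold.
\begin{enumerate}
\item If $x$ runs forever, then $g^qf_0^Q\in I_x^{[Q]}$ for every power $Q$ of
$p$. In particular $f_0\in I_x^*$.
\item If $x$ stops at an odd time, then $f_0\in I_x^F$.
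\item If $x$ stops at an even time, then $f_0\notin I_x^*$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $x^{(0)}=x$. Like the proof of Lemma \ref{step}, we use that $\varphi$
commutes with raising all coordinates to the power $q$. As long as
$\varphi^n(x)$ is defined, repeated application of Lemma \ref{step}(i) yields
points $x^{(n)}\in\O^N$ with the value $\varphi^n(x)^{[q^n]}$ at $t=0$. It also
yields maps $T_n\in\operatorname{GL}_2(S_g)$, given by elements
$\Phi^{(n)}\in tS$, which carry $L_{x^{(n)}}^{[q]}$ onto $L_{x^{(n+1)}}$. We put
$v_{n+1}=T_n(v_n^{[q]})$.

Starting from Lemma \ref{cech} and applying the maps $T_n^{[Q]}$, we obtain by
induction on $n$ that
\begin{equation}\label{equiv}
cf_0^{q^nQ}\in I_x^{[q^nQ]}\quad\Longleftrightarrow\quad
c\,v_n^{[Q]}\in S_g^2+L_{x^{(n)}}^{[Q]}
\end{equation}
for all $c\in S$ and all powers $Q\geq1$ of $p$.

Write $v_n=(\rho^qa_n,\rho b_n)$, so that $a_0=\xi$ and $b_0=0$. Since
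$g^{q-1}=\rho^{q^2-1}$, the recursion reads
$$a_{n+1}=b_n^q,\qquad b_{n+1}=a_n^q-\rho^{q-q^2}\Phi^{(n)}b_n^q\,.$$
By Lemma \ref{ringV}(ii) we have $\rho^{q-q^2}\Phi^{(n)}\in\rho V$. Hence all
$a_n,b_n$ lie in $V$, and
\begin{equation}\label{parity}
a_n\equiv\begin{cases}\xi^{q^n}&\text{for $n$ even}\\ 0&\text{for $n$ odd}
\end{cases}\qquad\bmod\rho V.
\end{equation}

(i). By Lemma \ref{ringV}(i) we have $v_n\in S_g^2+S_t^2$. Since
$gS_t^2\subseteq L_{x^{(n)}}$, it follows that $gv_n\in S_g^2+L_{x^{(n)}}$. So
\eqref{equiv} gives $gf_0^{q^n}\in I_x^{[q^n]}$ for all $n$. Raising this to the
powers $p^j\leq q$ gives the assertion.

For the other two statements suppose that $x$ stops at time $n$. We apply Lemma
\ref{step}(ii) to $x^{(n)}$. Since $g^q=\rho^{q^2+q}$, we get
$$T(v_n^{[q]})=\big((a_n/\rho)^q-\rho^{-q^2}\Psi b_n^q,\ \ \rho^qb_n^q\big).$$
Both $\rho^{-q^2}\Psi b_n^q$ and $\rho^qb_n^q$ lie in the ring
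$V\subseteq S_g+S_t$. The map $T^{[Q]}$ carries $S_g^2+L_{x^{(n)}}^{[qQ]}$ onto
$S_g^2+S_t^2$. Therefore \eqref{equiv} becomes
\begin{equation}\label{last}
cf_0^{q^{n+1}Q}\in I_x^{[q^{n+1}Q]}\quad\Longleftrightarrow\quad
c\,(a_n/\rho)^{qQ}\in S_g+S_t\,.
\end{equation}

(ii). If $n$ is odd, then $a_n/\rho\in V$ by \eqref{parity}. So the right side
of \eqref{last} holds with $c=1$.

(iii). Let $n$ be even. From $\xi(1-\xi)=\rho/s^2$ we get
$\xi^{q^n}\equiv\xi\bmod\rho S_t$. Together with \eqref{parity} this shows that
$(a_n-\xi)/\rho\in S_g+S_t$. The $S$-module $S_g+S_t$ is closed under $p$-th
powers. So the right side of \eqref{last} says that
$c(\xi/\rho)^{qQ}\in S_g+S_t$. By Lemma \ref{ringV}(iii), no $c\neq0$ satisfies
this for all large $Q$.
\end{proof}

\section{Undecidability}

It remains to combine the machine of Chapter 1 with Theorem \ref{orbit}, and to
return to the three problems of the introduction.

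\subsection{Proof of the Main Theorem}

Take $\Lambda$ and the points $x(n)$ from Proposition \ref{machine}, and form the
ring $B[\mu,\nu]$ of Situation \ref{local} for this matrix. We adjoin a
sufficiently large finite field, which we again call $k$, and normalize. The
number $q$ and the congruences of Proposition \ref{realize} are kept. We obtain a
geometrically integral normal $k$-algebra, finite over $k[\mu,\nu]$, with a
$k$-rational point above the origin. After inverting one element we get a ring
$A$ in which this is the only point above the origin and all other points are
smooth.

Let $K$ be any field containing $k(u)$, and put $R=A\otimes_kK$. Since $k$ is
perfect, $R$ is a geometrically normal domain of dimension two. Let $\fom$ be the
maximal ideal of the chosen point. Take $f_0$ from Situation \ref{local} and put
$$f_1=t^q,\qquad f_2=g,\qquad h_n=\sum_ix(n)_i\,t^q\beta_i\,.$$
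The elements $t^q\beta_i\in tA$ do not depend on $n$. So the sequence $h_n$ is
computable, and $I_n=(f_1,f_2,h_n)$ is $\fom$-primary.

Theorem \ref{orbit} applies both to $S=R_\fom$ and to its completion. Together
with Proposition \ref{machine} it shows that
$$f_0\notin(I_nS)^*\ \text{ for }n\in W_0,\qquad
f_0\in(I_nS)^F\ \text{ for }n\in W_1,$$
and that $g^qf_0^Q\in I_n^{[Q]}S$ for all $Q$ when $n$ lies in neither set. The
first statement implies $f_0\notin I_n^*$ in $R$. The other two descend to $R$,
because $I_n^{[Q]}$ is $\fom$-primary and hence equals $I_n^{[Q]}S\cap R$. \qed

\subsection{Consequences}

\begin{situation}\label{insep}
We apply the Main Theorem to a \emph{recursively inseparable} pair, that is, to
disjoint recursively enumerable sets $W_0,W_1$ such that no recursive set
contains $W_1$ and avoids $W_0$. Such pairs exist \cite[\S7.7]{Ro}. In particular
$W_0$ is not recursive, so its complement is not recursively enumerable. The
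ground field is $k(u)$.
\end{situation}

\begin{corollary}\label{between}
In Situation {\rm\ref{insep}}, let $I\mapsto I^{\rm cl}$ be any operation on
ideals of $R$ with $I^F\subseteq I^{\rm cl}\subseteq I^*$. Then no algorithm
decides, given $n$, whether $f_0\in I_n^{\rm cl}$. This applies in particular to
Frobenius closure, plus closure and tight closure.
\end{corollary}

\begin{proof}
The set $\{n:f_0\in I_n^{\rm cl}\}$ contains $W_1$ and avoids $W_0$.
\end{proof}

\begin{corollary}\label{witness}
In Situation {\rm\ref{insep}}, let $P\subseteq\NN$ be a recursively enumerable
set such that $f_0\in I_n^*$ for all $n\in P$. Then there are infinitely many
$n\notin P$ with $f_0\in I_n^*$. In particular $I_n^+\neq I_n^*$ for infinitely
many $n$.
\end{corollary}

\begin{proof}
Otherwise the complement of $W_0$ would be the union of $P$ and a finite set,
hence recursively enumerable. For the last assertion take
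$P=\{n:f_0\in I_n^+\}$. This set is recursively enumerable: one can list all
presentations of finite $R$-algebras $R'$, and test with Gr\"obner bases whether
$R\to R'$ is injective and whether $f_0\in I_nR'$.
\end{proof}

Every notion of finite witness which an algorithm can check leads to such a set
$P$. So Problem 2 cannot be rescued by replacing finite extensions with some
other class of this kind.

\begin{corollary}\label{affine}
In Situation {\rm\ref{insep}}, consider the affine-linear bundles of rank two
$$X_n=\Spec R[T_1,T_2,T_3]/(f_1T_1+f_2T_2+h_nT_3+f_0)\,\big|_{D(\fom)}$$
over the smooth surface $D(\fom)$. Then $X_n$ is an affine scheme if and only if
$n\in W_0$. In particular, no algorithm decides whether a smooth quasi-affine
variety of dimension four over $k(u)$ is affine.
\end{corollary}

\begin{proof}
Let an ideal be primary to a maximal ideal of height two in a normal excellent
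domain. Then an element lies in its solid closure if and only if the
corresponding bundle is not affine \cite[Proposition 1.3.2]{Br1}. In an algebra
of finite type over a field of positive characteristic, solid closure equals
tight closure \cite[Theorem 8.6]{Ho}.
\end{proof}

\begin{remark}\label{sharp}
The Main Theorem is optimal with respect to the dimension and the number of
generators. In a one-dimensional domain of finite type over a field, $I^*$ is
the contraction of $I$ from the normalization, and this can be computed. A
primary ideal with two generators in a normal surface is a parameter ideal, so
$I^*=I^+$ by Smith's theorem \cite{Sm}. Whenever $I^*=I^+$, membership is
decidable, as Hochster and Huneke observe in \cite[\S5]{HH2}: one searches in
parallel for a finite extension and for a failure of the defining condition with
a test element.
\end{remark}

\begin{remark}
The transcendental constant $u$ enters only through the codes $c_r$, where it
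gives the counters unlimited capacity. The surface itself is defined over a
finite field.
\end{remark}

\end{document}
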